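\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bv}{\mathbf v}
\newcommand{\bp}{\mathbf p}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Relativistic Fermi Acceleration]{Exponential Fermi Acceleration in the Relativistic Lorentz Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove exponential energy growth for a relativistic particle in a planar Lorentz gas with finite horizon and periodically moving scatterers. The motion is required to be slow compared with light and to satisfy an explicit open and dense condition. Then almost every photon gains energy exponentially fast, and so do the particles of mass $m$ and energy $E$ outside a fraction $O((m/E)^\beta)$. The proof combines growth lemmas with a comparison between the statistics of the dynamics in the two directions of time.
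\end{abstract}

\tableofcontents

\section{Introduction}

Fermi \cite{Fermi} explained the energies of cosmic rays by repeated reflections from moving magnetic clouds. His computation is relativistic. Each reflection multiplies the energy by a Doppler factor, gains are slightly more likely than losses, and so the energy of a typical particle should grow exponentially in time. The argument treats the collisions as independent random events. It leaves open whether the conclusion holds when the mirrors move in a prescribed way and the only randomness is in the initial condition.

Most mathematical work concerns Newtonian versions of the question, beginning with Ulam's ball between two walls \cite{Ulam}. There the energy is bounded if the wall moves smoothly \cite{Pu83,LL}, while singular motions can produce escaping orbits \cite{Zh,dSD}. In two dimensions, Loskutov, Ryabov and Akinshin \cite{LRA} studied the Lorentz gas with oscillating scatterers and conjectured that chaos in the frozen billiard suffices for acceleration. Kinetic approximations and simulations support this and predict quadratic growth of the Newtonian energy; see \cite{Ja,DL} and the survey \cite[Section 6.2]{De}. Gelfreich and Turaev \cite{GT} constructed individual orbits with exponentially growing energy by switching between two hyperbolic periodic orbits. Sets of infinite measure with exponential growth were obtained by Zhou \cite{Zhou} and by Karagulyan and Zhou \cite{KZ}, for rectangles with moving slits in resonance with the horizontal motion.

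The relativistic results that we know of concern special geometries or modified reflection laws. Light between two mirrors on a line is described by a circle map and is amplified at resonance \cite{Co}. Pustylnikov and Deryabin \cite{Pu95,DP} proved exponential growth for generalized billiards, in which the velocity is transformed at the boundary as if the wall were moving. They treat periodic action in a parallelepiped and monotone action in a general domain. For dispersing tables, Stenlund, Young and Zhang \cite{SYZ} proved loss of memory when the scatterers are displaced between collisions, but in their model no energy is exchanged.

In this paper we study the periodic Lorentz gas with moving scatterers and the exact reflection law of special relativity. We show that Fermi's prediction holds for a generic slow motion, with no assumption of resonance or of small amplitude. To our knowledge this is the first proof of Fermi acceleration for typical orbits of a dispersing billiard with moving scatterers.

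We use several ideas of other authors. Measures on unstable curves and their growth lemmas are due to Chernov and Dolgopyat \cite{CD,CM}; we use a bounded variation form, in the manner of Lasota and Yorke \cite{LY}. The passage from a finite-time drift on unstable curves to exponential growth above an energy threshold, through an exponential moment, follows \cite{KZ}. Lemma \ref{recip} is Etherington's reciprocity law \cite{Et}. The principle that contraction of phase volume measures the asymmetry between the two directions of time comes from the theory of entropy production \cite{GC,Ru}. The accelerating orbits of Section \ref{slow} are built in the spirit of \cite{GT}.

\section{Main Result}

The speed of light is $1$. Events are written $X=(t,q)$, and $\la X,X\ra=-t^2+|q|^2$. A \emph{moving table} is a smooth time-periodic family of finitely many disjoint closed topological discs, the scatterers, in a flat two-dimensional torus. Let $\Sigma$ be the surface swept out in space-time by their boundaries. We call the table \emph{dispersing} if the following conditions hold.
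\begin{enumerate}
\item[(H1)] $\Sigma$ is timelike. We denote by $\nu$ its unit normal pointing out of the scatterers, and put $\II(\xi,\xi')=\la d\nu(\xi),\xi'\ra$.
\item[(H2)] $\II(\xi,\xi)>0$ for every nonzero $\xi\in T\Sigma$ with $\la\xi,\xi\ra\ge0$.
\item[(H3)] Every null line meets the interior of a scatterer.
\end{enumerate}
A particle of mass $m\ge0$ has momentum $p=E(1,v)$ with $\la p,p\ra=-m^2$. It moves along straight lines and is reflected at $\Sigma$ by
\[
p\longmapsto p-2\la p,\nu\ra\nu .
\]
Particles with $m=0$ are called photons.

A \emph{Sinai table} is a table at rest whose scatterers have positive curvature and which satisfies (H3). Let $(Q_s)_{s\in\mathbb R/\mathbb Z}$ be a smooth loop of Sinai tables on a fixed torus, and let $A(s)$ be the area outside the scatterers. For large $T$ the moving table $Q_{t/T}$ is dispersing. A periodic orbit of $Q_{s_0}$ without tangencies is hyperbolic, so it persists for nearby $s$; let $\ell(s)$ be its length. We call the loop \emph{non-degenerate} if, for some $s_0$ and some such orbit,
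\begin{equation}\label{nondeg}
\frac{d}{ds}\Big|_{s=s_0}\frac{\ell(s)^2}{A(s)}\ne0 .
\end{equation}

\begin{thm}[Main Theorem]\label{main}
Let $(Q_s)$ be a non-degenerate loop of Sinai tables. For every sufficiently large $T$ there are $\chi,\beta,C>0$ with the following property. Let a particle of mass $m\ge0$ and energy $E_0>m$ leave any point of the boundary of the moving table $Q_{t/T}$ at any moment, and let $E(t)$ be its energy a time $t$ later. Then for every $t_*\ge0$,
\begin{equation}\label{concl}
E(t)\ge e^{\chi t}E_0\qquad\text{for all }t\ge t_*,
\end{equation}
except for a set of initial directions of Lebesgue measure at most
\[
C\big(e^{-\beta t_*}+(m/E_0)^\beta\big).
\]
\end{thm}

By Fubini's theorem, almost every photon satisfies $\liminf t^{-1}\log E(t)\ge\chi$. For $m>0$ the same holds on a set of infinite Liouville measure, whose relative measure tends to $1$ at high energies. Faster than exponential growth is impossible at high energy, since Doppler factors and collision rates are bounded. In physical units $T$ is the period multiplied by the speed of light. So the theorem applies to any given non-degenerate motion once the speed of light is large enough.

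Non-degeneracy is an open and dense condition. Indeed, the shortest segment between two scatterers in the plane is a periodic orbit, and $\ell'$ depends only on the velocity of the boundary at its two ends, whereas $A'$ is an integral over the whole boundary. For example, take discs of radius $R(s)\in(\sqrt3/4,1/2)$ on the unit triangular lattice, as in \cite{DL}. Then $\ell=2-4R$ and $A=\sqrt3/2-\pi R^2$, and $\ell^2/A$ is strictly decreasing in $R$. Hence every non-constant $R(s)$ is allowed.

We deduce Theorem \ref{main} from a criterion which does not require slow motion. It involves unstable curves, which are one-parameter families of diverging trajectories (Definition \ref{unst}). A photon orbit is called \emph{accelerating} if it stays uniformly away from tangencies and its energy grows at least exponentially (Definition \ref{reg}).

\begin{thm}\label{crit}
Suppose that in a dispersing moving table every unstable curve of photons contains a point with an accelerating orbit. Then the conclusion of Theorem \ref{main} holds for this table.
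\end{thm}

We do not determine the size of $\chi$, which Fermi's argument suggests is of order $T^{-2}$. We also do not treat degenerate loops, massive particles of low energy, or the Newtonian model.

The difficulty is that the photon dynamics has no known invariant measure, and that the time of collision is a variable with no a priori hyperbolicity. So we do not try to compute the mean Doppler factor. Our strategy is to compare the two directions of time. The weights with which an orbit segment occurs forward and backward differ by its Doppler factor. Long pieces of an accelerating orbit are therefore seen much more often in the future of a typical point than in its past. On the other hand, if the energy grew slowly on a substantial set, then volume would be almost preserved there, and the two frequencies would have to agree. This forces a positive drift in finite time, which persists for massive particles of high energy and can be iterated.

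The paper is organized as follows. Section \ref{prelim} computes the derivative of the collision map, and Section \ref{hyp} constructs invariant cones. Section \ref{growth} contains the growth lemma and a deviation estimate. Section \ref{shadow} relates length on unstable curves to phase volume. In Section \ref{finite} we prove the finite-time drift. In Section \ref{accel} we prove Theorem \ref{crit} and verify its hypothesis for slow motions.

\section{Preliminaries}\label{prelim}

In this section we define the collision map of a dispersing moving table and linearize it. The letter $C$ denotes constants depending only on the table, unless another dependence is indicated. We write $a\asymp b$ if $C^{-1}\le a/b\le C$.

\subsection{The Collision Map}

Put $\mu=m/E$ and $V=p/E=(1,v)$, so that $|v|^2=1-\mu^2$. We only consider particles with $\mu\le\mu_0$, where $\mu_0>0$ will be decreased finitely many times. Fix a smooth periodic function $\phi$ on space-time which is positive outside the scatterers, negative inside, and satisfies $d\phi=\la\nu,\cdot\ra$ on $\Sigma$.

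If a line with velocity $V$ is tangent to $\Sigma$, then $\phi$ has second derivative $\II(V,V)$ along it at the point of contact. By (H2) this is positive when $\mu_0$ is small. Hence there is $\tau_->0$ such that a particle which leaves $\Sigma$ cannot return in time less than $\tau_-$. By (H3) and compactness there is $\tau_+$ such that every segment of duration $\tau_+$ with $\mu\le\mu_0$ enters a scatterer.

A \emph{state} is a pair $x=(X,p)$ with $X\in\Sigma$ and
\[
w:=\la V,\nu\ra\ge0 .
\]
We use the coordinates $(X,\theta,\log E)$, where $\theta$ is the direction of $v$. The collision map $F$ sends $x$ to the state $x'=(X',p')$ just after the next collision, where $X'=X+\tau V$. A tangency counts as a collision with $w'=0$. The Doppler factor $D=E'/E$ satisfies $D\asymp1$. Quantities at $x_k=F^kx$ carry the index $k$.

For photons the evolution of $(X,\theta)$ does not depend on $E$. These pairs form a compact three-dimensional manifold with boundary, time being taken modulo the period. We fix a Riemannian metric on it, with volume $\Leb$. Distances between photon states always refer to this metric.

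Reversing time gives another dispersing moving table. Exchanging incoming and outgoing momenta identifies its states with ours by a diffeomorphism, and its collision map with $F^{-1}$. So every result below also holds backward in time.

\subsection{The Linearized Map}

Consider a photon state, and put $e=(0,-\sin\theta,\cos\theta)$. Define $U$ by
\[
\la U,Y\ra=\det(V,\nu,Y)\qquad\text{for all }Y .
\]
Then $U\neq0$ is tangent to $\Sigma$ and orthogonal to $V$. A direct computation gives $\det(V,Y,e)=\la V,Y\ra$ for every $Y$. Hence $\la U,e\ra=w$ and $\la U,U\ra=w^2$, and $U=\pm V$ when $w=0$. By (H2),
\[
\kappa:=2\,\II(U,U)\asymp1 .
\]
Let $Z$ be the multiple of the tangential part of $\partial_t$ for which $\la Z,V\ra=-1$. For a massive particle we define $U$, $Z$ and $\kappa$ from the null vector with the same $\theta$. A tangent vector to the space of states is written $\bv=(a,b,z,y)$, where
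\[
\xi:=\delta X=aU+bZ,\qquad z=\delta\theta,\qquad y=\delta\log E .
\]

By a \emph{flight} we mean a segment from $\Sigma$ to $\Sigma$ with $w,w'\ge0$ and $\tau\in[\tau_-,\tau_+]$. We allow it to meet $\Sigma$ in between, and use $dF$ for the derivative of the corresponding branch. In the variables $(X,\theta,\mu^2,\tau)$ the flights form a compact set.

\begin{lemma}\label{lin}
The matrix $L=w'\,dF$ is a smooth function of the flight, also at $w'=0$ and at $\mu=0$. For photons, after changing the signs of both $a'$ and $z'$,
\begin{align}
w'a'&=wa+\tau z+O(|b|),\label{l1}\\
z'&=z/D+\kappa'a'+O(|b|),\label{l2}\\
b'&=b/D,\qquad y'=y+O(|a'|+|z|+|b|).\label{l3}
\end{align}
\end{lemma}

\begin{proof}
We have $\xi'=\xi+\tau\,\delta V+\delta\tau\,V$. Since $\xi'$ is tangent to $\Sigma$,
\begin{equation}\label{dtau}
Dw'\,\delta\tau=\la\xi+\tau\,\delta V,\nu'\ra .
\end{equation}
Apart from $\delta\tau$, all terms of $dF$ are smooth in the flight. This proves the first claim.

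For photons $\delta V=ze$, so $\la\xi',V\ra=\la\xi,V\ra$. As $p'-p$ is normal to $\Sigma$, this gives $E'b'=Eb$. For the same reason $\det(p',\nu',\cdot)=\det(p,\nu',\cdot)$. Therefore $\la U',V\ra=0$ and
\[
\la U',e\ra=\la p,\nu'\ra/E'=-w' .
\]
Pairing $\xi'$ with $e$ gives $-w'a'=wa+\tau z+O(|b|)$. Next we differentiate $p'=p+2E'w'\nu'$ and pair the result with $U'$. This yields
\[
E'w'z'=-Ew'z+2E'w'\,\II(\xi',U'),
\]
that is, $z'=-z/D+\kappa'a'+O(|b|)$. The estimate for $y'$ holds because $\log D$ is a smooth function of $(X',\theta)$.
\end{proof}

\section{Hyperbolicity}\label{hyp}

In this section we construct an invariant cone field, common to photons and to massive particles of high energy. We then describe how the singularities cut curves tangent to it. Put
\[
\|\bv\|=wa+\tfrac12\tau_-z,\qquad
\cC=\Big\{0\le a\le\frac{4z}{3\kappa},\quad |b|\le\eta_0z,\quad |y|\le K_0\|\bv\|\Big\}.
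\]
On $\cC$ the linear function $\|\bv\|$ is comparable to $z$ and to the Euclidean norm. We use it to measure the length $|W|$ of a curve $W$ tangent to $\cC$. The cone contains the vector $\bp=(0,0,1,0)$.

\begin{prop}[Invariant Cone]\label{cone}
For suitable $\eta_0,K_0,\mu_0$ there are $\Lambda>1$ and closed convex cones $\cC^+$, with $\cC\setminus\{0\}\subset\operatorname{int}\cC^+$, such that for every flight the following hold.
\begin{enumerate}
\item[(a)] $L$ maps $\cC^+\setminus\{0\}$ into the interior of $\pm\cC$.
\item[(b)] For $\bv\in\cC$ we have $\|L\bv\|\asymp\|\bv\|$ and $\|L\bv\|\ge\Lambda w'\|\bv\|$, the sign of $L\bv$ being ignored.
\item[(c)] If $w$ is small, then $|dw(\bv)|\asymp\|\bv\|$ for $\bv\in\cC$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider a photon and $\bv\in\cC$, and let $\eta_0$ be small. By \eqref{l1}, $w'a'\asymp z$ and $w'a'\ge\Lambda\|\bv\|$ for some $\Lambda>1$. In particular $a'\ge z/C$. Then \eqref{l2} gives, after decreasing $\Lambda$,
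\[
z'\asymp a',\qquad z'\ge\tfrac9{10}\kappa'a',\qquad Dz'\ge\Lambda z .
\]
By \eqref{l3}, $|b'|\le\eta_0z'/\Lambda$ and $|y'|\le(K_0/\Lambda+C)\|\bv'\|$. For large $K_0$ the image thus satisfies all inequalities defining $\cC$ with a uniform margin. After multiplication by $w'$ these estimates extend to $w'=0$.

If $w=0$, then $\la e,\nu\ra=\pm1$ and $U=\pm V$. Hence
\[
dw(\bv)=z\la e,\nu\ra+\II(\xi,V)=\pm z\pm\tfrac12\kappa a+O(|b|),
\]
which is at least $z/4$ in absolute value. By compactness of the set of flights, all these properties persist for small $\mu$, with a slightly smaller $\Lambda$, and (a) persists for a slightly larger cone.
\end{proof}

By (a) and Birkhoff's theorem \cite{Bi}, the projective action of $L$ contracts the Hilbert metric of $\cC^+$ by a uniform factor $\vartheta_0<1$. On the directions in $\cC$ this metric is equivalent to the angle. For a $C^{1,1}$ curve tangent to $\cC$, let its \emph{curvature} be the essential supremum of the Hilbert norm of the derivative of $[a:b:z:y]$ with respect to length.

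Along an image curve the flight is a uniformly Lipschitz function of length, because $F^{-1}$ contracts and $\tau=t'-t$. By the chain rule, curvature at most $K$ becomes curvature at most $\vartheta_0K+C$. We fix $K$ with $\vartheta_0K+C\le K$.

\begin{definition}[Unstable curves]\label{unst}
An \emph{unstable curve} is a $C^{1,1}$ curve of states of a given mass which is tangent to $\cC$ and has curvature at most $K$. A \emph{pencil} is an unstable curve on which $X$ and $E$ are constant.
\end{definition}

Smooth pieces of images of unstable curves are unstable curves. On such a piece the contraction factor of $F^{-1}$,
\begin{equation}\label{g}
g=\frac{w'\|\bv\|}{\|L\bv\|}\le\min\{\Lambda^{-1},Cw'\},
\end{equation}
is uniformly Lipschitz. The angle $\theta$ is monotone along an unstable curve. Hence the length of a short one is comparable to the distance between its ends. By (c), $w$ can vanish only at the ends.

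\begin{definition}[Regular orbits]\label{reg}
The flight from $x$ to $Fx$ is \emph{$\rho$-regular} if $w,w'\ge\rho$, and $\phi\ge\rho$ at all its points whose time distance from both ends is at least $\tau_-/3$. An orbit is $\rho$-regular if all its flights are. A photon orbit is \emph{accelerating} if, for some $\rho,\alpha>0$ and $H\ge1$, it is $\rho$-regular and $E_n\ge H^{-1}e^{\alpha n}E_0$ for all $n\ge0$.
\end{definition}

\begin{lemma}[Singularities]\label{cut}
For every $\eta>0$ there is $\delta>0$ such that the following holds for every unstable curve $W$ with $|W|\le\delta$. The image $FW$ consists of at most $1+\tau_+/\tau_-$ smooth pieces, each of length at most $\eta$. On all pieces but at most one, $w'\le\eta$. Moreover, the points of $W$ whose flight is not $\rho$-regular form a set of length at most $C\rho$.
\end{lemma}

\begin{proof}
By compactness it suffices to consider curves in a small neighbourhood of a given state $x^*$. Follow the straight line of $x^*$ until it first enters a scatterer. It does so transversally. Before that it has at most $\tau_+/\tau_-$ tangencies, at each of which $\phi$ has a nondegenerate minimum.

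For $x$ near $x^*$, let $d_j(x)$ be the minimum of $\phi$ along the line of $x$ near the $j$-th tangency. This is a smooth function. Its differential at $x^*$ is the right side of \eqref{dtau} for the flight ending at that tangency. For that flight $w'=0$, so $L\bv$ vanishes whenever this differential does. By Proposition \ref{cone}, each $d_j$ is therefore monotone along $W$, with derivative bounded away from zero.

The collision occurs near the $j$-th tangency if $j$ is the first index with $d_j\le0$. It occurs near the transversal point if all $d_j$ are positive. Each alternative defines an interval of $W$, whose image is close to a fixed state and is therefore short. In all alternatives but the last, $w'$ is small.

Finally, for small $\rho$ a flight which is not $\rho$-regular has $w<\rho$, or $w'<\rho$, or $0<d_j<\rho$ for some $j$. These sets have length at most $C\rho$, by Proposition \ref{cone}(c), by \eqref{g}, and by the bound on the derivative of $d_j$, respectively.
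\end{proof}

\section{Growth Lemma and Deviation Estimates}\label{growth}

In this section we show that expansion prevails over cutting, and deduce a large deviation bound. We fix a small $\eta$ in Lemma \ref{cut}, as required in the next proof, and a corresponding small $\delta\le1$. From now on unstable curves have length at most $\delta$.

\subsection{The Growth Lemma}

A \emph{family} $\cG$ is a finite collection of unstable curves $W_i$ with densities $\psi_i\ge0$ of bounded variation. We regard it as a measure, of total mass $|\cG|$. We extend each $\psi_i$ by zero beyond the ends of $W_i$ and put
\[
\cZ(\cG)=\tfrac12\sum_i\Var\psi_i .
\]
Thus $\sum_i\sup\psi_i\le\cZ(\cG)$, and a single curve with density $1$ has $\cZ=1$. Decomposing the densities into their level sets shows that, for $h_2\geq 0$,
\begin{equation}\label{layer}
\int_Wh\ge h_1|W|-h_2\ \text{ for all }W
\quad\Longrightarrow\quad
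\int h\,d\cG\ge h_1|\cG|-h_2\cZ(\cG).
\end{equation}

\begin{lemma}[Growth Lemma]\label{gl}
There are $\vartheta<1$ and $B\ge4/\delta$ such that the push-forward $F^n_*\cG$ is a family with
\[
\cZ(F_*^n\cG)\le\vartheta^n\cZ(\cG)+(1-\vartheta^n)B|\cG|,
\]
as long as $\mu\le\mu_0$ along the orbits.
\end{lemma}

\begin{proof}
It is enough to treat $n=1$ and a single curve $W$ with density $\psi$. On a piece $W'$ of $FW$ the new density is $g\cdot\psi\circ F^{-1}$. Restricting $\psi$ to an interval does not increase its variation, and $g$ is Lipschitz. So the variation of the new density is at most $(\sup_{W'}g+C|W'|)\Var\psi$. By \eqref{g} and Lemma \ref{cut}, the sum of these factors is at most $\vartheta:=\Lambda^{-1}+C\eta$. We choose $\eta$ so that $\vartheta<1$.

It remains to cut the pieces longer than $\delta$. Divide such a piece into intervals with lengths in $[\delta/4,\delta/2]$, and cut each at a point where the density does not exceed its mean over that interval. This adds at most $4|\cG|/\delta$ to $\cZ$. We take $B=4/(\delta(1-\vartheta))$.
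\end{proof}

\subsection{A Large Deviation Bound}

Let $h$ be a bounded Lipschitz function of orbit segments $(x_0,\dots,x_N)$. We view it as a function of $x_0$, and write $h^{(n)}=\sum_{j<n}h\circ F^{jN}$.

\begin{lemma}\label{ld}
Suppose that $\int_Wh\ge h_1|W|-h_2$ for all unstable curves of photons, where $h_2\geq0$. For every $h_0<h_1-h_2B$ there are $\lambda,C>0$, depending also on $h$ and $h_0$, such that
\[
\int_W e^{-\lambda h^{(n)}}\le Ce^{-\lambda h_0n}\qquad\text{for all }W\text{ and }n .
\]
For massive particles, suppose that the hypothesis holds on all curves with $\mu\le\mu_1$, where $\mu_1$ is so small that $\mu\le\mu_0$ during the next $N$ steps. At each time $0,N,\dots,(n-1)N$ delete those curves of the image family which contain a state with $\mu>\mu_1$. Then the same bound holds for the integral over the surviving points.
\end{lemma}

\begin{proof}
Put $\cG'=F^N_*(e^{-\lambda h}\cG)$. On each curve of $F^N_*\cG$ the function $h$ is uniformly Lipschitz, since $F^{-1}$ contracts. By \eqref{layer} and Lemma \ref{gl}, for small $\lambda$,
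\begin{align*}
|\cG'|&\le(1-\lambda h_1+C\lambda^2)|\cG|+\lambda h_2\cZ(\cG),\\
\cZ(\cG')&\le(1+C\lambda)\big((1-\vartheta^N)B|\cG|+\vartheta^N\cZ(\cG)\big).
\end{align*}
The matrix of this system is nonnegative. At $\lambda=0$ its leading eigenvalue $1$ is simple, with left eigenvector $(1,0)$ and right eigenvector $(1,B)$. Hence its leading eigenvalue is $1-\lambda(h_1-h_2B)+O(\lambda^2)$. This is less than $e^{-\lambda h_0}$ for small $\lambda>0$, and we iterate. Deleting curves decreases both $|\cG|$ and $\cZ(\cG)$.
\end{proof}

\section{Shadowing and Reciprocity}\label{shadow}

In this section we consider only photons. Our aim is Lemma \ref{vol}, which bounds the length of a subset of an unstable curve by the volume of a neighbourhood of its image.

Let $J_n(x)$ be the factor by which $dF^n$ expands $\bp$ at $x$. Every vector in $\cC$ is expanded by a comparable factor. Indeed, after one step any two unit vectors of $\cC$ are bounded by constant multiples of each other in the order defined by the cone, and this order is preserved. Let $\check J_n(x)$ be the corresponding factor for the reversed segment $(x_n,\dots,x_0)$.

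Two segments of length $n$ are \emph{$\eps$-close} if $\dist(x_k,\tilde x_k)<\eps$ for $0\le k\le n$. We identify a segment with its first point. Throughout the section $\rho$ is small and $\eps\le\rho^3$. If the flight of $x$ is $\rho$-regular, then by the implicit function theorem $F$ is smooth on the ball of radius $\rho^2/C$ about $x$, with $w'\ge\rho/2$ and $|dF|\le C/\rho$ there. Time reversal changes $\rho$ only by a bounded factor, which does not affect the arguments.

\subsection{Distortion and Shadowing}

\begin{lemma}[Distortion Control]\label{dist}
Let $x$ be a $\rho$-regular segment of length $n$, let $W$ be an unstable curve, and put $\Delta=C\exp(Cn\eps/\rho)$.
\begin{enumerate}
\item[(a)] For segments $\eps$-close to $x$, the value of $\log(E_k/E_0)$ differs from that of $x$ by at most $Ck\eps$.
\item[(b)] The points of $W$ which are $\eps$-close to $x$ lie on an arc of length at most $\Delta\eps/J_n(x)$.
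\item[(c)] If $|W|\ge2\eps$ and some point of $W$ is $\eps/2$-close to $x$, then $W$ contains an arc of length $\eps/(\Delta J_n(x))$ whose points are $3\eps/4$-close to $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a segment $C\eps$-close to $x$, the flights differ from those of $x$ by $O(\eps)$. This gives (a). The matrices $L$ also differ by $O(\eps)$. Since their projective actions are contractions, the directions of the images of $\bp$ differ by $O(\eps)$ at every step. By \eqref{g}, each factor of $J_n$ then changes by a factor $\exp O(\eps/\rho)$. So along such segments the expansion of $W$ equals $J_n(x)$ up to a factor $\Delta$.

For (b), take the arc between two points which are $\eps$-close to $x$. Its length is at most $C\eps$. Suppose that the same is true of its $k$-th image. Then $F$ is smooth on that image, and the next image has length at most $C\eps/\rho\le\delta$. Its ends are within $2\eps$ of each other, so its length is again at most $C\eps$, with the same constant. At time $n$ we obtain (b).

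For (c), extend an arc from the given point until its $n$-th image has length $\eps/C$. The earlier images are shorter, so all points of the arc are $3\eps/4$-close to $x$. The bound on the expansion gives its length.
\end{proof}

\begin{lemma}[Shadowing]\label{sh}
Let $x$ be a $\rho$-regular segment of length $n$, and let $H\ge1$. Suppose that every segment $\eps$-close to $x$ satisfies $E_k\ge E_0/H$ for $0\le k\le n$.
\begin{enumerate}
\item[(a)] Every event $X\in\Sigma$ within $\eps/(CH)$ of $X_0$ is the starting point of a segment $\eps/2$-close to $x$.
\item[(b)] Suppose that an unstable curve has a point within $\eps/(CH^2)$ of $x_0$, at length at least $\eps$ from both ends. Then it contains a point which is $\eps/2$-close to $x$.
\end{enumerate}
The constant $C$ does not depend on $n$.
\end{lemma}

\begin{proof}
Let $S$ be the set of states $\eps$-close to $x$ whose $n$-th collision lies on the local integral curve of the line field $Z$ through $X_n$. Its tangent vectors are the variations with $a_n=0$. By Proposition \ref{cone}(a), no nonzero vector of $\cC^+$ has $a_n=0$. In particular $\bp$ does not, so $S$ is locally a graph $\theta=\theta_*(X)$.

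Take a variation with $a_n=0$. Put $Y_k=w_ka_k$ and $b_*=\max_k|b_k|$. By \eqref{l3}, $b_*\le H|b_0|$. With alternating signs, \eqref{l1} and \eqref{l2} read
\[
Y_{k+1}-Y_k=\tau_kz_k+O(b_*),\qquad z_k=z_{k-1}/D_k+\kappa_ka_k+O(b_*).
\]
Suppose that $|Y_k|$ is maximal at an index $0<k<n$, say with $Y_k>0$. The first equation gives $z_k\le Cb_*$ and $z_{k-1}\ge-Cb_*$. The second then gives $a_k\le Cb_*$. Since $Y_n=0$, in all cases $\max|Y_k|\le C(|a_0|+b_*)$. The first equation now bounds the $z_k$ with $k<n$, and the second bounds the $a_k$ and $z_n$. Thus
\[
\max_{k\le n}\big(|a_k|+|b_k|+|z_k|\big)\le CH|\xi_0| .
\]
We can therefore continue $\theta_*$ from $X_0$ along the radii of the disc of radius $\eps/(CH)$. By this bound the segments remain $\eps/2$-close to $x$, so the continuation never stops. This proves (a), and shows that $|d\theta_*|\le CH$.

For (b), put $\Theta=\theta-\theta_*(X)$. The form $d\Theta$ equals $1$ on $\bp$ and does not vanish on $\cC^+\setminus\{0\}$, so it is positive there. As $\cC$ lies uniformly inside $\cC^+$, we get $d\Theta(\bv)\ge\|\bv\|/C$ on $\cC$. At a point within $\eps'$ of $x_0$ we have $|\Theta|\le CH\eps'$. So an unstable curve through that point meets $\{\Theta=0\}$ within length $CH\eps'$. For $\eps'=\eps/(CH^2)$, with $C$ large enough, this happens over the disc.
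\end{proof}

\subsection{Reciprocity and Volume}

\begin{lemma}[Reciprocity]\label{recip}
For a segment without tangencies, $E_0w_0\,\check J_n\asymp E_nw_n\,J_n$.
\end{lemma}

\begin{proof}
For two variations with $b=\tilde b=0$, equations \eqref{l1} and \eqref{l2} show that $E_kw_k(a_k\tilde z_k-\tilde a_kz_k)$ does not depend on $k$. Take the pencil issued from $X_0$ and the pencil converging to $X_n$, that is, $(a_0,z_0)=(0,1)$ and $(\tilde a_n,\tilde z_n)=(0,1)$. Then $E_0w_0|\tilde a_0|=E_nw_n|a_n|$. By Proposition \ref{cone}, applied in both directions of time, $|a_n|\asymp J_n$ and $|\tilde a_0|\asymp\check J_n$.
\end{proof}

\begin{lemma}[Volume Estimate]\label{vol}
Let $\Gamma$ be a measurable subset of an unstable curve, and let $H\ge1$, $R>0$. Suppose that the segments of length $n$ starting in $\Gamma$ are $\rho$-regular and satisfy
\[
E_n\le RE_0,\qquad E_n\le HE_k\quad(0\le k\le n).
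\]
Put $\eps=\rho^3/(2n)$. Let $\Gamma^*$ be the set of final states of the segments which are $\eps$-close to a segment starting in $\Gamma$. Then
\[
|\Gamma|\le CRH^2n^2\rho^{-7}\Leb(\Gamma^*).
\]
\end{lemma}

\begin{proof}
With this choice of $\eps$ the factor $\Delta$ is bounded. For $x\in\Gamma$ let $\Omega(x)$ be the set of final states of the segments $\eps$-close to $x$. By Lemma \ref{dist}(a), the reversed segment of $x$ satisfies the hypothesis of Lemma \ref{sh}, with $CH$ in place of $H$. So every event within $\eps/(CH)$ of $X_n$ is the end of a segment $\eps/2$-close to $x$. Apply Lemma \ref{dist}(c) to the backward pencil at each of these events. By Fubini's theorem and Lemma \ref{recip},
\[
\Leb\Omega(x)\ge\frac{\eps^3}{CH^2\check J_n(x)}\ge\frac{\rho\,\eps^3}{CRH^2J_n(x)} .
\]
Choose a maximal set of points $x^i\in\Gamma$ of which no two are $2\eps$-close. The sets $\Omega(x^i)$ are disjoint subsets of $\Gamma^*$. By maximality and Lemma \ref{dist}(b), $|\Gamma|\le C\eps\sum_i1/J_n(x^i)$. Combining the two estimates gives the claim.
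\end{proof}

\section{Energy Growth in Finite Time}\label{finite}

In this section we assume the hypothesis of Theorem \ref{crit}. We first construct an observable whose forward and backward averages are different. Then we use Lemma \ref{vol} to show that this is incompatible with slow growth of the energy.

\begin{lemma}\label{test}
There are $N\ge1$, $c_0>0$ and a Lipschitz function $h$ of photon segments of length $N$, independent of the energy, such that for all $n$ and all unstable curves $W$ of photons
\begin{align}
\big|\{x\in W:\ h^{(n)}(x)<n/2\}\big|&\le Ce^{-c_0n},\label{fw}\\
\Leb\{F^{nN}x:\ h^{(n)}(x)>n/4\}&\le Ce^{-c_0n}.\label{bw}
\end{align}
\end{lemma}

\begin{proof}
Put $r=1/(4B)$, and let $W$ be an unstable curve of length $r$. Its middle third contains a point $\zeta$ with an accelerating orbit, with constants $\rho,\alpha,H$. We may assume that $\rho$ is small. Choose $\eps\le\min\{\rho^3,r/4\}$ so small that, for every $N$, Lemma \ref{dist} holds for the first $N$ steps of $\zeta$ with $\Delta=Ce^{\alpha N/4}$, and all $\eps$-close segments satisfy $E_k\ge E_0/H$.

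By Lemma \ref{sh}(b) there is a neighbourhood of $W$, \emph{independent of $N$}, in which every unstable curve of length $r$ has a point $\eps/2$-close to $\zeta$ for $N$ steps. Up to scaling of the energy, the unstable curves of length $r$ form a compact set. So finitely many of these neighbourhoods cover it. Let $\zeta^i$ be the corresponding orbits, with constants $\rho_i,\alpha_i,H_i,\eps_i,\Delta_i$. Define
\[
h(x_0,\dots,x_N)=\sum_i\frac{4\Delta_iJ_N(\zeta^i)}{\eps_i}\,
\max\Big\{0,\ 1-\frac1{\eps_i}\max_{k\le N}\dist(x_k,\zeta^i_k)\Big\}.
\]

By Lemma \ref{dist}(c), $\int_Wh\ge1$ whenever $|W|\ge r$. As $h\ge0$ and $|W|\le1$, every unstable curve satisfies $\int_Wh\ge|W|-r$. Lemma \ref{ld} with $h_0=2/3$ and Markov's inequality give \eqref{fw}.

Now let $\check W$ be an unstable curve of the reversed table, and regard $h$ as a function of the final state $x_N$. By Lemma \ref{dist}(b), applied backward, and Lemma \ref{recip},
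\[
\int_{\check W}h\le\sum_i\frac{4\Delta_i^2J_N(\zeta^i)}{\check J_N(\zeta^i)}
\le C\sum_i\frac{H_i}{\rho_i}\,e^{-\alpha_iN/2}.
\]
We fix $N$ so large that this is at most $1/(10B)$. Apply Lemma \ref{ld} to $-h$ in the reversed table, with $h_1=0$ and $h_0=-1/5$. It follows that the final states with $h^{(n)}>n/4$ meet every backward pencil in a set of exponentially small length. Integration over $\Sigma$ gives \eqref{bw}.
\end{proof}

\begin{prop}\label{drift}
There are $N_0\ge1$ and $\mu_1>0$ such that, for every mass $m\ge0$ and every unstable curve $W$ on which $\mu\le\mu_1$,
\[
\int_W\log\frac{E_{N_0}}{E_0}\ge(B+2)|W|-1 .
\]
\end{prop}

\begin{proof}
We begin with photons. Put $\eta=c_0/(30N)$, let $n$ be a large multiple of $N$, and set $\rho=e^{-\eta n}$. By Lemma \ref{gl}, all images of $W$ are families with $\cZ\le C$. We remove three subsets from $W$.

First we remove the points for which one of the first $n$ flights is not $\rho$-regular. By Lemma \ref{cut} their length is at most $Cn\rho$.

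Next we remove the remaining points for which $E_k\le e^{-9\eta n}E_j$ for some $j<k\le n$. Given $j$, take the first such $k$. Then $E_k\le E_i$ for $j\le i\le k$. Apply Lemma \ref{vol} to each curve of the family at time $j$, with $H=1$ and $R=e^{-9\eta n}$, and bound $\Leb(\Gamma^*)$ by the total volume. Summing over $j$ and $k$, we find that these points have length at most $Cn^4e^{-2\eta n}$.

Finally we remove the points with $h^{(n/N)}<n/(2N)$. By \eqref{fw} their length is at most $Ce^{-30\eta n}$.

Let $\Gamma$ be the set of remaining points with $E_n\le e^{\eta n}E_0$. On $\Gamma$ we have
\[
E_k\ge e^{-9\eta n}E_0\ge e^{-10\eta n}E_n\qquad(0\le k\le n).
\]
So Lemma \ref{vol} applies with $R=e^{\eta n}$ and $H=e^{10\eta n}$. Since $h$ is Lipschitz and $\eps\to0$, the segments which define $\Gamma^*$ have $h^{(n/N)}>n/(4N)$ when $n$ is large. By \eqref{bw},
\[
|\Gamma|\le Cn^2e^{28\eta n}\,e^{-30\eta n}.
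\]
Hence $E_n\ge e^{\eta n}E_0$ on $W$ outside a set of exponentially small length. Everywhere $|\log(E_n/E_0)|\le Cn$. So for a large $n=N_0$, independent of $W$,
\begin{equation}\label{phot}
\int_W\log\frac{E_{N_0}}{E_0}\ge(B+2)|W|-\tfrac12 .
\end{equation}

Now suppose that the proposition fails for a sequence of curves on which $\sup\mu\to0$. The integrand is bounded, so their lengths are bounded below. After scaling the energy, a subsequence converges in $C^1$ to an unstable curve of photons. Only finitely many points of that curve have a tangency within $N_0$ steps. At every other point the orbit segments converge. Dominated convergence now contradicts \eqref{phot}.
\end{proof}

\section{Exponential Acceleration}\label{accel}

In this section we first iterate the drift of Proposition \ref{drift}. Then we construct accelerating orbits in slowly moving tables, which completes the proof of the Main Theorem.

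\subsection{From Finite to Infinite Time}

\begin{proof}[Proof of Theorem \ref{crit}]
Decrease $\mu_1$ so that $\mu\le\mu_1$ implies $\mu\le\mu_0$ during the next $N_0$ steps. We may assume that $m/E_0\le\mu_1$, since otherwise the claim is trivial for large $C$. The initial states form a bounded number of pencils. Apply Lemma \ref{ld} to $h=\log(E_{N_0}/E_0)$, with $h_0=1$. Let $W_j$ be the set of initial directions which are not deleted before time $jN_0$. Then
\[
\int_{W_j}\big(E_{jN_0}/E_0\big)^{-\lambda}\le Ce^{-\lambda j}.
\]
The function $\log E$ has bounded oscillation on an unstable curve. So a point deleted at time $jN_0$ has $E_{jN_0}\le Cm/\mu_1$. By Markov's inequality, the directions that are ever deleted have measure at most
\[
C(m/E_0)^\lambda\sum_{j\geq0}e^{-\lambda j}\le C(m/E_0)^\lambda .
\]
In the same way, the points of $W_j$ with $E_{jN_0}<e^{j/2}E_0$ have measure at most $Ce^{-\lambda j/2}$. We sum over $j\ge j_*$. Outside a set of measure $C(e^{-\lambda j_*/2}+(m/E_0)^\lambda)$, the orbit is defined for all time and $E_{jN_0}\ge e^{j/2}E_0$ for all $j\ge j_*$.

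A block of $N_0$ collisions lasts at most $N_0\tau_+$ and changes the energy by a bounded factor. This gives \eqref{concl} with $\chi=1/(4N_0\tau_+)$ for large $t_*$. Small values of $t_*$ are covered by increasing $C$.
\end{proof}

\subsection{Slowly Moving Tables}\label{slow}

Let $(Q_s)$ be a non-degenerate loop. As $T\to\infty$, the table $Q_{t/T}$ near a time $t$ with $t/T\to s$ converges smoothly, after translation in time, to the frozen table $Q_s$. The constants of Sections \ref{prelim}--\ref{growth} were obtained from compactness arguments involving single flights. So the cones and the constants $\tau_\pm,K,\delta,\vartheta,B$ can be chosen in the same way for all large $T$ and all frozen tables.

Let $(r,\varphi)$ be the usual collision coordinates of $Q_s$, and let $\mathbf P$ be the invariant probability measure proportional to $\cos\varphi\,dr\,d\varphi$. In a frozen table the evolution of $(r,\varphi)$ does not depend on $t$. Our unstable curves project to increasing curves, whose images are unstable in the usual sense.

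Let $u$ be the normal velocity of $\partial Q_s$ with respect to $s$, counted positive out of the scatterers. For the moving table, $\nu=(u/T,\mathbf n)+O(T^{-2})$, where $\mathbf n$ is the spatial normal. So a photon has $\log D=2u\cos\varphi/T+O(T^{-2})$. Put
\[
I=E\sqrt{A(t/T)},\qquad
f_s=(2u\cos\varphi)\circ F+\frac{A'(s)}{2A(s)}\,\tau,\qquad
S_nf_s=\sum_{k<n}f_s\circ F^k .
\]
If segments of length $n$ of the moving tables converge to a segment of $Q_s$ without tangencies, then
\begin{equation}\label{adiab}
T\log(I_n/I_0)\longrightarrow S_nf_s .
\end{equation}
The function $f_s$ has mean zero. Indeed, $A'=-\int u\,dr$, so the mean of $2u\cos\varphi$ is $-\pi A'/(2|\partial Q_s|)$, while the mean free path is $\pi A/|\partial Q_s|$.

We use the following facts about Sinai tables \cite[Chapters 4--7]{CM}.
\begin{itemize}
\item $F$ is mixing with respect to $\mathbf P$.
\item Almost every point of an unstable curve has a local stable manifold, and vice versa. Both laminations are absolutely continuous.
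\item The forward sums of $f_s$ at two points of a local stable manifold differ by a bounded amount. The same holds for backward sums along unstable manifolds.
\item Under $\mathbf P$, the law of $n^{-1/2}S_nf_s$ converges to a centred normal law with variance $\sigma_s^2\ge0$. If $\sigma_s=0$, then $f_s=\Phi\circ F-\Phi$ for some $\Phi\in L^2$.
\end{itemize}

\begin{lemma}\label{clt}
The same limit law holds with respect to normalized length on every unstable curve of $Q_s$. Moreover $\sigma_{s_0}>0$.
\end{lemma}

\begin{proof}
By Eagleson's theorem \cite{Ea}, the limit law holds for every probability measure absolutely continuous with respect to $\mathbf P$. Normalized length on an unstable curve is the projection of such a measure along local stable manifolds. This proves the first claim.

The second claim follows by a standard argument (cf.\ \cite{BSC}), which we recall. Write $f=f_{s_0}$. Let $x$ be a point of the orbit in \eqref{nondeg}, and let $k$ be its period. The first variation of length is $\ell'=-\sum2u\cos\varphi$. Hence
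\[
S_kf(x)=-\ell'+\frac{A'\ell}{2A}\ne0 .
\]
Suppose that $f=\Phi\circ F-\Phi$, and choose $M$ with $\mathbf P(|\Phi|\le M)>1/2$. By the ergodic theorem, two typical points of a local stable manifold visit this set at a common time. So $\Phi$ is essentially bounded on almost every local stable manifold, and likewise on almost every local unstable manifold.

We can thus choose a family of unstable manifolds crossing the local stable manifold of $x$, and a family of stable manifolds crossing its local unstable manifold, as follows. Both families have positive measure, their members extend a definite distance on each side of the crossing, and $|\Phi|\le M'$ almost everywhere on them.

By the inclination lemma, for large $j$ the image of the first family under $F^{jk}$ crosses the second. By absolute continuity it does so in a set of positive measure. The corresponding segments follow the periodic orbit, so on them $S_{jk}f=jS_kf(x)+O(1)$. But also $|S_{jk}f|\le2M'$, a contradiction for large $j$.
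\end{proof}

Put $r_1=1/(24B)$. By Lemma \ref{gl}, for any unstable curve $W$ and all large $n$ the family $F^n_*W$ has $\cZ\le2B|W|$. Hence
\begin{equation}\label{long}
\text{at least $3/4$ of its mass lies on curves of length at least $3r_1$.}
\end{equation}
A \emph{move} of duration $n\geq1$ from $W$ is a closed arc of $W$ which has no tangencies during $n$ steps, and which $F^n$ maps onto an unstable curve of length $r_1$.

\begin{lemma}\label{move}
There are an interval $\mathcal I$ around $s_0$ and an integer $n_1$ with the following property. For every $\eta>0$ there are $n_2$, $\rho>0$ and $T_0$ such that, for $T\ge T_0$, every unstable curve of photons of length $r_1$ in $Q_{t/T}$ admits a $\rho$-regular move of duration $n\le n_2$ on which
\[
T\log(I_n/I_0)\ge-2\eta n .
\]
If the midpoint of the curve has $t/T\in\mathcal I$, the move can be chosen with $n\le n_1$ and $T\log(I_n/I_0)\ge1/2$.
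\end{lemma}

\begin{proof}
First let $W$ be a curve of length $r_1$ in a frozen table $Q_s$. The oscillation of $S_nf_s$ over the preimage of a curve of $F^n_*W$ is at most a constant $C$, because $F^{-1}$ contracts. By Lemma \ref{clt}, the proportion of $W$ on which $S_nf_s>C-\eta n$ tends to $1$. For $s=s_0$, the proportion on which $S_nf_s>C+1$ tends to $1/2$. By \eqref{long}, for large $n$ each of these sets meets the preimage of a curve of length at least $3r_1$.

Take the middle part of that curve, of length $2r_1$. Its preimage is a closed arc without tangencies, since $w$ vanishes only at the ends of unstable curves. On this arc $S_nf_s>-\eta n$, respectively $S_nf_{s_0}>1$.

By continuity and \eqref{adiab}, this arc provides a move with the required bound for every curve of $Q_{t/T}$ that is $C^1$-close to $W$ after translation in time, when $T$ is large and $t/T$ is close to $s$. The pairs $(s,W)$ form a compact set, up to translation in time and scaling of the energy. Every sequence of curves of length $r_1$ with $T\to\infty$ has a subsequence converging to such a pair. A finite cover of the pairs with $s=s_0$ gives $\mathcal I$ and $n_1$, which do not depend on $\eta$. A finite cover of all pairs gives $n_2$, $\rho$ and $T_0$.
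\end{proof}

\begin{proof}[Proof of the Main Theorem]
Put $G=|\mathcal I|/(4n_1\tau_+)$, and apply Lemma \ref{move} with $\eta=G\tau_-/8$. Let $T$ be large and let $W$ be any unstable curve of photons. By \eqref{long} it admits a move. Starting from the resulting curve, perform the moves of Lemma \ref{move} one after another, using the second kind whenever $t/T\in\mathcal I$. This gives a nested sequence of closed arcs of $W$. The orbit of their common point is $\rho'$-regular for some $\rho'>0$.

Each period contains at least $T|\mathcal I|/(2n_1\tau_+)$ moves of the second kind. Together they increase $\log I$ by at least $G$. The other moves beginning in that period contain at most $2T/\tau_-$ collisions, so they decrease $\log I$ by at most $4\eta/\tau_-=G/2$. Thus $\log I$ grows by at least $G/2$ per period. Since $I\asymp E$, the orbit is accelerating.

So the table $Q_{t/T}$ satisfies the hypothesis of Theorem \ref{crit}, and the Main Theorem follows.
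\end{proof}

\end{document}
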